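\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref,fullpage,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\overline{B}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{BiLipschitz decomposition of Lipschitz maps into length manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Carnot group of topological dimension $n$, or any Ahlfors regular, linearly locally contractible $n$-manifold, and let $Y$ be an $n$-manifold with an arbitrary length metric. We show that a Lipschitz map $f:X\to Y$ splits on each ball into a controlled number of biLipschitz pieces and a set whose image has small Hausdorff content. The bounds are effective and do not depend on $Y$, which need not be doubling. This extends theorems of G.~C.~David and, in equal dimensions, of Li, and it gives a Sard theorem for spaces with no differentiable structure. We also map every nonabelian Carnot group onto a Loewner space by a regular map with no biLipschitz pieces, so the topological hypothesis on $Y$ cannot be replaced by a Poincar\'e inequality.
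\end{abstract}

\maketitle

\section{Introduction}

We write $\Hd^Q_\infty$ for Hausdorff $Q$-content. The three metric conditions in our main theorem are recalled in Section \ref{s:prelim}. Every Carnot group satisfies the two conditions on $X$, and every length space has bounded turning.

\begin{theorem}\label{t:main}
Let $X$ be a complete metric space which is a topological $n$-manifold and is Ahlfors $Q$-regular and linearly locally contractible up to scale $R$. Let $Y$ be a metric space of bounded turning which is homeomorphic to a subset of an $n$-manifold. Suppose the three conditions hold with constant $L$. There is $C=C(n,Q,L)$ such that the following is true.

Let $\delta\in(0,1/2)$, let $f:B(x_0,R)\to Y$ be $1$-Lipschitz, and put $E=\cB(x_0,R/2)$. Then there are compact sets $F_1,\dots,F_J\subseteq E$, with $J\le\exp(\delta^{-C})$, such that
\begin{align}
\Hd^Q_\infty\Big(f\Big(E\setminus\bigcup_{i=1}^J F_i\Big)\Big)\le\delta R^Q \label{e:garbage}
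\end{align}
and
\begin{align}
d(f(x),f(y))\ge C^{-1}\delta^2\,d(x,y)\qquad\text{for all }x,y\in F_i,\ 1\le i\le J. \label{e:bilip}
\end{align}
If $Y$ is also linearly locally contractible up to scale $R$ with constant $L$, then the same holds for every compact $E\subseteq\cB(x_0,R/2)$ and every $1$-Lipschitz map $f:E\to Y$.
\end{theorem}

Decompositions of this kind go back to David \cite{david} and Jones \cite{jones}, who treated maps into Euclidean space. Schul \cite{schul} showed that when the domain is Euclidean, the target may be any metric space and the constants do not depend on it. Meyerson \cite{meyerson} obtained a decomposition for maps between Carnot groups under a discretizability assumption, and Li \cite{li} removed that assumption. These arguments for Carnot groups compare $f$ with group homomorphisms, so they need a very special target.

Heinonen and Semmes \cite[Question 24]{hs} asked whether a Lipschitz map from a subset of the Heisenberg group to an arbitrary metric space has a biLipschitz piece of positive measure as soon as its image has positive $\Hd^4$-measure. Le Donne, Li and Rajala \cite{llr} answered this negatively, with a target that is an Ahlfors regular topological $3$-manifold. Related counterexamples are in \cite{laakso,bw,ls}. One is left to ask which targets are admissible. Theorem \ref{t:main} says that for maps defined on balls of the Heisenberg group, every length metric on every $3$-manifold is admissible. As in Schul's theorem, the constants do not depend on the target.

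The closest earlier result is that of G.~C.~David \cite[Theorem 1.1]{david-gc}. He proved a decomposition theorem when $X$ and $Y$ are both complete, oriented, Ahlfors $Q$-regular, linearly locally contractible $n$-manifolds and every weak tangent of $Y$ is again an $n$-manifold. He notes that regularity of $Y$ can be relaxed to doubling together with an upper mass bound. His proof is by compactness, and the constants depend on the space $Y$ itself. Theorem \ref{t:main} removes the assumptions on weak tangents, doubling, measure, completeness of $Y$, and orientation. It weakens contractibility of $Y$ to bounded turning, and it gives effective bounds. Other positive results, which assume differentiability or a version of David's condition, are in \cite{dk,bate}.

The proof also shows that almost every value of $f$ is a regular value, although there is no derivative.

\begin{corollary}\label{c:sard}
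Let $X$ and $Y$ be as in Theorem \ref{t:main}, with $X$ connected, and let $f:X\to Y$ be Lipschitz. There is a set $Z\subseteq X$ with $\Hd^Q(f(Z))=0$ such that for each $x\notin Z$ there is $c>0$ for which
\begin{enumerate}[(a)]
\item $f(B(x,r))\supseteq B(f(x),cr)$ for all small $r$;
\item $d(f(p),f(q))\ge c\,d(p,q)-o(r)$ as $r\to0$, uniformly for $p,q\in B(x,r)$.
\end{enumerate}
\end{corollary}

Thus every blow-up of $f$ at $x$ is a biLipschitz homeomorphism. For example, if a length $n$-manifold contains a Lipschitz image of positive $\Hd^Q$-measure of a Carnot group $G$ of topological dimension $n$ and Hausdorff dimension $Q$, then it has a tangent cone biLipschitz equivalent to $G$.

Part of the argument needs no manifolds at all. It gives a substitute for Jones's theorem that holds for every Ahlfors regular domain and every target.

\begin{theorem}\label{t:connected}
Let $X$ be complete and Ahlfors $Q$-regular up to scale $R$ with constant $L$, let $Y$ be any metric space, and let $f:X\to Y$ be $1$-Lipschitz. For $\delta\in(0,1/2)$ and $E=\cB(x_0,R/2)$ there are compact sets $F_1,\dots,F_J\subseteq E$, with $J\le\exp(\delta^{-C})$, such that \eqref{e:garbage} holds and
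\begin{align*}
\diam f(\Gamma)\ge C^{-1}\delta^2\,d(x,y)
\end{align*}
whenever $x,y\in F_i$ and $\Gamma\subseteq X$ is a connected set containing $x$ and $y$. Here $C=C(Q,L)$. In particular, if $f$ is a homeomorphism onto a space of bounded turning, then $f$ is biLipschitz on each $F_i$.
\end{theorem}

None of the hypotheses on $Y$ in Theorem \ref{t:main} can be omitted. The example of \cite{llr} shows that bounded turning is needed. A $1/2$-H\"older Peano curve, viewed as a Lipschitz map from the snowflaked line to the plane, shows that the two manifolds must have the same dimension (see \cite{david-gc}). For this reason our theorem does not contain the case of \cite{li} in which the target group has larger topological dimension than the domain. Finally, Proposition \ref{p:loewner} shows that the conclusion can fail when $X$ is a Carnot group and $Y$ is geodesic, Ahlfors $Q$-regular and supports a $1$-Poincar\'e inequality. The target constructed for Carnot groups in \cite[Corollary A.18]{bw} is, by contrast, purely PI unrectifiable.

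Like the proofs in \cite{jones,schul,li}, ours has three steps: a Carleson estimate, a weak biLipschitz estimate at the good locations and scales, and a coding argument. The difference lies in the quantity that is summed. We measure no deviation from affine maps. We count \emph{double points}, that is, points that share their image with another point at a given distance. Almost every fiber is finite, so double points satisfy a Carleson estimate (Section \ref{s:carleson}). In Section \ref{s:weak} we show that where double points are scarce, $f$ has odd local degree. The image of a small ball around $x$ then covers a ball around $f(x)$. If a distant point $y$ had $f(y)$ close to $f(x)$, a whole neighborhood of $y$ would consist of double points, which is a contradiction.

Several ingredients are borrowed. The maximal function argument that produces a regular piece is from David and Semmes \cite[Chapter 12]{ds}. Degree theory was used to find biLipschitz pieces in \cite{david,david-gc,dkk}. Lemma \ref{l:odd} is a quantitative, mod $2$ form of the existence of stable values for light maps, which was used by Bonk and Kleiner \cite{bk}.

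\section{Preliminaries and notations}\label{s:prelim}

All metrics are denoted by $d$. Open and closed balls are written $B(x,r)$ and $\cB(x,r)$. The content $\Hd^Q_\infty(A)$ is the infimum of $\sum_i(\diam A_i)^Q$ over countable covers of $A$. It is at most the Hausdorff measure $\Hd^Q(A)$ and has the same null sets. For subsets of the domain we write $|A|=\Hd^Q(A)$. We use the $5r$-covering lemma and the Lebesgue density theorem \cite[Chapter 1]{heinonen}. Manifolds are metrizable and have no boundary.

Let $L\ge1$. A space is \emph{Ahlfors $Q$-regular up to scale $R$} if
\begin{align*}
L^{-1}r^Q\le\Hd^Q(B(x,r))\le Lr^Q\qquad\text{for all }x\text{ and }0<r\le R.
\end{align*}
If it is also complete, then closed balls of radius less than $R$ are compact. A space is \emph{linearly locally contractible up to scale $R$} if each ball $B(x,r)$ with $r\le R$ can be contracted to a point inside $B(x,Lr)$. In that case $B(x,r)$ lies in a connected subset of $B(x,Lr)$, and any map of a sphere into $B(x,r)$ extends to a map of the disc into $B(x,Lr)$. A space has \emph{bounded turning} if any two points $y,y'$ lie in a connected set of diameter at most $L\,d(y,y')$.

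Homology is singular homology with coefficients in $\Z/2$. If $K$ is a compact subset of an $n$-manifold $\cM$, then a class in $H_n(\cM,\cM\setminus K)$ is determined by its restrictions to the groups $H_n(\cM,\cM\setminus\{y\})=\Z/2$, $y\in K$. There is a \emph{fundamental class}, all of whose restrictions are $1$ \cite[Lemma 3.27]{hatcher}.

Let $U$ be a relatively compact open subset of an $n$-manifold, let $f:\overline U\to\cM$ be continuous, and let $y\notin f(\partial U)$. The degree $\deg(f,U,y)\in\Z/2$ is the image of the fundamental class under
\begin{align*}
f_*:H_n(U,U\setminus f^{-1}(y))\to H_n(\cM,\cM\setminus\{y\}).
\end{align*}
It depends on $U$ only through $U\cap f^{-1}(y)$, and it vanishes if that set is empty. It is locally constant in $y\notin f(\partial U)$. Suppose now that $f$ takes values in $Y\subseteq\cM$, where $Y$ carries a metric of bounded turning. For balls in $Y$ we then have
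\begin{align}
f(\partial U)\cap B(y,t)=\emptyset\quad\Longrightarrow\quad\deg(f,U,\cdot)\text{ is constant on }B(y,t/L). \label{e:degree}
\end{align}
For maps defined on balls, this is the only use we make of the geometry of $Y$.

Both parts of Theorem \ref{t:main} will be proved for continuous maps $f:B(x_0,R)\to Y$ that are Lipschitz relative to a compact set $E$, in the sense that
\begin{align}
d(f(x),f(e))\le d(x,e)\qquad\text{for all }x\in B(x_0,R)\text{ and }e\in E. \label{e:relative}
\end{align}
The usual Whitney construction (compare \cite[Section 5]{semmes}) reduces the second part to this case.

\begin{lemma}\label{l:extension}
There is $C=C(Q,L)$ with the following property. Let $X$ be Ahlfors $Q$-regular up to scale $R$, let $Y$ be linearly locally contractible up to scale $CR$, and let $E\subseteq\cB(x_0,R/2)$ be compact and nonempty. Every $1$-Lipschitz map $f:E\to Y$ has a continuous extension to $B(x_0,R)$ such that $d(f(x),f(e))\le C\,d(x,e)$ for all $x\in B(x_0,R)$ and $e\in E$.
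\end{lemma}

\begin{proof}
Cover $B(x_0,R)\setminus E$ by balls $B(w_i,s_i)$ with $s_i=\dist(w_i,E)/10$ such that the balls $B(w_i,s_i/5)$ are disjoint. Intersecting balls have comparable radii, so the cover is locally finite and its nerve has bounded dimension. Send the $i$th vertex to $f(e_i)$, where $e_i\in E$ is nearest to $w_i$. Extend over the skeleta by contractibility, so that each simplex containing the $i$th vertex has image of diameter at most $Cs_i$. Compose with the map to the nerve given by a partition of unity. For $x\in B(w_i,s_i)$ and $e\in E$ we get $d(f(x),f(e))\le Cs_i+d(e_i,e)\le C'd(x,e)$. This also gives continuity at the points of $E$.
\end{proof}

\subsection{A Loewner target with no biLipschitz pieces}
This subsection is not used in the rest of the paper. A metric measure space supports a \emph{$1$-Poincar\'e inequality} if there is $C$ such that
\begin{align*}
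\inf_{a\in\R}\int_{B(y,t)}|u-a|\,d\mu\le Ct\int_{B(y,Ct)}g\,d\mu
\end{align*}
for every ball, every continuous $u$ and every upper gradient $g$ of $u$. Carnot groups support one \cite{jerison}. A proper geodesic Ahlfors $Q$-regular space that supports one is a Loewner space \cite[Theorem 5.7]{hk}. A Lipschitz map is \emph{regular} if the preimage of each ball is covered by boundedly many balls of the same radius.

The construction follows the shortcut method of \cite{laakso,llr}. The new feature is that our shortcuts have length zero and are attached along pieces of hypersurfaces.

\begin{proposition}\label{p:loewner}
Let $G$ be a nonabelian Carnot group of Hausdorff dimension $Q$. There are a proper geodesic Ahlfors $Q$-regular space $Y$ supporting a $1$-Poincar\'e inequality and a regular $1$-Lipschitz surjection $\pi:G\to Y$ that is not biLipschitz on any set of positive measure.
\end{proposition}

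\begin{proof}
Let $s\ge2$ be the step of $G$. Choose a central one-parameter subgroup $z(t)$ in the last layer with $d(0,z(t))=|t|^{1/s}$. Let $X_1$ be a unit horizontal vector, let $\xi:G\to\R$ be the corresponding coordinate, and put $G_0=\ker\xi$. Note that $\xi$ is a $1$-Lipschitz homomorphism. Let $\lambda$ be Haar measure on $G_0$ and its cosets.

Let $S_0\subseteq G_0\cap\cB(0,1)$ be the compact set of infinite products $g_1g_2\cdots$ with $g_j\in G_0$ and $d(0,g_j)\le2^{-j}$. It contains the ball of $G_0$ of radius $2^{-j-1}$ about $g_1\cdots g_j$. Hence
\begin{align}
\lambda(S_0\cap B(p,t))\ge ct^{Q-1}\qquad\text{for }p\in S_0\text{ and }0<t\le1. \label{e:thick}
\end{align}

Put $r_k=200^{-k}$. We define \emph{gates} of level $k\ge1$ by induction. Take a maximal $10r_k$-separated set among the points at distance at least $10r_k$ from all earlier gates. For each point $a$ of this set, create the two twin gates
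\begin{align*}
S=a\,\delta_{r_k/8}(S_0),\qquad S'=S\,z(r_k^s),
\end{align*}
where $\delta_r$ is the dilation. Distinct gates of level at most $k$ are at least $r_k/2$ apart.

Every $w\in G$ is within $30r_k$ of one of the points $a$ of level $k$. Indeed, at most one earlier gate meets $B(w,40r_k)$, and it lies in a level set of $\xi$. So one of the points $w\exp(\pm20r_kX_1)$ is at distance at least $20r_k$ from all earlier gates.

An \emph{itinerary} is a finite sequence of walks and jumps. A walk goes from any $p$ to any $q$ and costs $d(p,q)$. A jump of level $k$ goes from a point $p$ of a gate of level $k$ to the point $p\,z(\pm r_k^s)$ of its twin. It costs nothing and has \emph{drift} $\pm r_k^s$. Since $z$ is central, an itinerary from $x$ to $y$ with cost $\ell$ and total drift $\theta$ satisfies
\begin{align}
d(y,x\,z(\theta))\le\ell. \label{e:central}
\end{align}
The infimum of the costs is a pseudometric on $G$. Let $Y$ be the associated metric space and $\pi$ the quotient map. Then $Y$ is a length space and $\pi$ is $1$-Lipschitz.

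We claim the following for each $k\ge1$.
\begin{enumerate}
\item[$(*_k)$] If all jumps of an itinerary have level greater than $k$ and its endpoints are at least $r_k/2$ apart, then its cost is at least $r_k/4$.
\end{enumerate}
Fix a bound on the levels used and argue by downward induction on $k$. The claim is trivial when no jumps are allowed. Assume $(*_j)$ for all $j>k$, and take any itinerary, of cost $\ell$. For $j>k$, list its jumps of level at most $j$. For two consecutive jumps in the list, either the second starts in the gate where the first ended, or the part between them costs at least $r_j/4$. So the list splits into at most $1+4\ell/r_j$ blocks, each of which goes back and forth between two twin gates. The jumps of level $j$ therefore have total drift at most $(r_j+4\ell)r_j^{s-1}$ in absolute value. Summing over $j$, the total drift $\theta_k$ of the jumps of level greater than $k$ satisfies
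\begin{align}
|\theta_k|\le2(r_{k+1}+4\ell)\,r_{k+1}^{s-1}. \label{e:drift}
\end{align}
If $\ell<r_k/4$, this is at most $4\cdot200^{1-s}r_k^s\le(r_k/4)^s$, and \eqref{e:central} gives $(*_k)$. In particular \eqref{e:drift} holds for all itineraries and all $k\ge0$.

We now describe the preimage of a ball $B(\pi(x),t)$. Let $k\ge1$ be maximal with $r_k\ge100t$, or let $k=0$ if there is no such $k$. Put $b=9t+2r_{k+1}$. Then $b\le209t$, and $b\le r_k/10$ if $k\ge1$. In an itinerary from $x$ of cost less than $t$, the jumps of level at most $k$ form at most one block. By \eqref{e:central} and \eqref{e:drift}, that block starts in a gate within distance $b$ of $x$. There is at most one such gate. Using \eqref{e:central} and \eqref{e:drift} again, we obtain two cases.
\begin{enumerate}[(i)]
\item If no gate of level at most $k$ is within distance $b$ of $x$, then $\pi^{-1}(B(\pi(x),t))\subseteq\cB(x,b)$.
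\item Otherwise let $S$ be that gate, let $p\in S$ satisfy $d(x,p)\le b$, and let $p'=p\zeta$ be the twin point, with $\zeta$ central. Then $\pi^{-1}(B(\pi(x),t))\subseteq B(p,3b)\cup B(p',3b)$.
\end{enumerate}
So $\pi$ is regular and $Y$ is proper, hence geodesic. The preimage also contains $B(x,t)$. Thus the pushforward $\mu$ of $\Hd^Q$ gives balls of radius $t$ mass comparable to $t^Q$, and $Y$ is Ahlfors $Q$-regular.

Let $g$ be an upper gradient of $u$ on $Y$. Then $\tilde g=g\circ\pi$ is an upper gradient of $\tilde u=u\circ\pi$. In case (i), the Poincar\'e inequality for $B(\pi(x),t)$ follows from that of $G$. In case (ii), both balls are mapped into $B(\pi(x),Ct)$, and it remains to compare the averages of $\tilde u$ on them. Let
\begin{align*}
T=\{q\exp(\tau X_1):q\in S\cap B(p,t),\ 0\le\tau\le t\}\subseteq B(p,3b).
\end{align*}
In these coordinates Haar measure is a multiple of $d\lambda(q)\,d\tau$, so $|T|\ge ct^Q$ by \eqref{e:thick}. We have $\tilde u(q)=\tilde u(q\zeta)$ for $q\in S$. Integrating along the horizontal segments gives
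\begin{align*}
\int_T|\tilde u(w)-\tilde u(w\zeta)|\,dw\le t\int_T\tilde g+t\int_{T\zeta}\tilde g.
\end{align*}
The Poincar\'e inequality of $G$ compares the averages on $T$ and $T\zeta$ with those on $B(p,3b)$ and $B(p',3b)$. This proves the Poincar\'e inequality in $Y$.

Finally, let $w$ be a density point of a set $A$. For each $k$ there are points $a$ and $a\,z(r_k^s)$ in $B(w,32r_k)$ with the same image under $\pi$. They are $r_k$ apart, and both are within $o(r_k)$ of $A$. So $\pi$ is not biLipschitz on $A$.
\end{proof}

\section{Holes and double points}\label{s:carleson}

In this section $X$ is complete and Ahlfors $Q$-regular up to scale $R=1$, and $Y$ is any metric space. The set $E\subseteq\cB(x_0,1/2)$ is compact, and $f:B(x_0,1)\to Y$ is continuous and satisfies \eqref{e:relative}. We fix $M\ge2^{Q+1}L$ and $\epsilon\in(0,1/2)$. Constants $C$ depend only on $Q$ and $L$.

We first pass to a set on which $f$ is regular. Define
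\begin{align*}
E_1&=\{x\in E:|E\cap f^{-1}(B(f(x),r))|\le Mr^Q\text{ for all }r>0\},\\
E_2&=\{x\in E_1:|E_1\cap\cB(x,r)|\ge r^Q/M\text{ for all }r\in(0,1]\}.
\end{align*}
Both sets are compact. The definition of $E_1$ gives
\begin{align}
|E_1\cap f^{-1}(A)|\le M(\diam A)^Q\qquad\text{for all }A\subseteq Y. \label{e:upper}
\end{align}

\begin{lemma}\label{l:regular}
We have $\Hd^Q_\infty(f(E\setminus E_2))\le C/M$. Moreover, if $t\le1$, then a $t$-separated subset of $E_2$ whose image has diameter at most $5t$ has at most
\begin{align*}
N:=18^QM^2
\end{align*}
points.
\end{lemma}

\begin{proof}
Each point of $f(E\setminus E_1)$ is the center of a ball $B(y,r)$ with $|E\cap f^{-1}(B(y,r))|>Mr^Q$. The $5r$-covering lemma in $Y$ gives $\Hd^Q_\infty(f(E\setminus E_1))\le10^Q|E|/M$.

The same lemma in $X$ covers $E_1\setminus E_2$ by balls $B(x_i,r_i)$ with $|E_1\cap B(x_i,r_i)|<r_i^Q/M$ such that the balls $B(x_i,r_i/5)\subseteq B(x_0,1)$ are disjoint. Hence $|E_1\setminus E_2|\le C/M$. As $f$ is $1$-Lipschitz on $E$, the first statement follows.

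Given $m$ points as in the second statement, let $A$ be the part of $E_1$ within distance $t/3$ of them. Then $|A|\ge m(t/3)^Q/M$ and $\diam f(A)\le6t$. Now \eqref{e:upper} gives $m\le N$.
\end{proof}

We may assume that $E_2$ is nonempty. From here on $r_k=2^{-k}$. For $k\ge6$ define the holes and the double points at scale $r_k$ by
\begin{align*}
A_k&=\{w\in X:\epsilon r_k/2\le\dist(w,E_2)\le11r_k\},\\
D_k&=\{p\in E_1:f(p)=f(q)\text{ for some }q\in X\text{ with }\epsilon r_k\le d(p,q)\le4r_k\}.
\end{align*}
These are compact subsets of $B(x_0,1)$. The point $q$ is not required to lie in $E$.

\begin{lemma}\label{l:carleson}
We have $\sum_{k\ge6}|A_k\cup D_k|\le CM\log(1/\epsilon)$.
\end{lemma}

\begin{proof}
A point lies in at most $C\log(1/\epsilon)$ of the sets $A_k$, so only the sets $D_k$ need an argument. Fix $t\in(0,1/16)$. Cover $\{q:\dist(q,E)\le1/16\}$ by balls $W_j=B(w_j,s_j)$ centered in that set, with
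\begin{align*}
s_j=\tfrac12\max\{t,\dist(w_j,E)\},
\end{align*}
such that the balls $B(w_j,s_j/5)$ are disjoint. Then $\sum_js_j^Q\le C$. By \eqref{e:relative} we have $\diam f(W_j)\le6s_j$. Let $m(p)$ be the number of $j$ with $f(p)\in\overline{f(W_j)}$. By \eqref{e:upper},
\begin{align*}
\int_{E_1}m\le M\sum_j(6s_j)^Q\le CM.
\end{align*}

Fix $p\in E_1$. For each $k$ with $\epsilon r_k\ge t$ and $p\in D_k$, choose $q_k$ as in the definition of $D_k$. It lies in some $W_j$ that is counted by $m(p)$. We claim that $d(p,q_k)\ge s_j$. This is clear if $s_j=t/2$, and otherwise $d(p,q_k)\ge\dist(q_k,E)\ge s_j$. So if $q_k$ and $q_l$ lie in the same $W_j$, their distances to $p$ differ by a factor of at most $3$, and $r_k/r_l\le12/\epsilon$. Each $W_j$ thus accounts for at most $C\log(1/\epsilon)$ values of $k$. It follows that
\begin{align*}
\sum_{k:\,\epsilon r_k\ge t}|D_k|\le C\log(1/\epsilon)\int_{E_1}m\le CM\log(1/\epsilon).
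\end{align*}
Now let $t\to0$.
\end{proof}

For $x\in E_2$ and $k\ge0$, call the pair $(x,k)$ \emph{good} if $k\ge6$ and
\begin{align*}
|(A_k\cup D_k)\cap B(x,11r_k)|<(\epsilon r_k)^Q/M.
\end{align*}
Otherwise call it \emph{bad}. Fubini's theorem and Lemma \ref{l:carleson} give
\begin{align}
\sum_{k\ge0}|\{x\in E_2:(x,k)\text{ is bad}\}|\le CM^2\epsilon^{-Q}\log(1/\epsilon). \label{e:bad}
\end{align}
The next lemma contains all that we need to know about good pairs.

\begin{lemma}\label{l:good}
Let $(x,k)$ be good and put $r=r_k$.
\begin{enumerate}[(a)]
\item For $y\in Y$ and $4\epsilon r\le t\le r$, the open set
\begin{align*}
P(y,t):=B(x,10r)\cap f^{-1}(B(y,t))
\end{align*}
is covered by at most $N$ balls of radius $t$. Its connected components have diameter at most $2Nt$.
\item Every point of $B(x,9r)$ is within $2\epsilon r$ of a point $p\in E$ such that
\begin{align}
f^{-1}(f(p))\cap B(p,4r)\subseteq B(p,\epsilon r). \label{e:simple}
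\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
Every $w\in B(x,10r)$ satisfies $\dist(w,E_2)<\epsilon r$. Otherwise $B(w,\epsilon r/2)$ would be a subset of $A_k\cap B(x,11r)$ of measure at least $(\epsilon r)^Q/M$.

For (a), take a maximal $t$-separated subset of $P(y,t)$ and move each of its points into $E_2$ by less than $\epsilon r\le t/4$. The new set is $t/2$-separated. By \eqref{e:relative} its image has diameter at most $5t/2$. By Lemma \ref{l:regular} it has at most $N$ points. On a connected subset of $P(y,t)$, the values of a distance function form an interval covered by at most $N$ intervals of length $2t$. This gives the bound on diameters.

For (b), let $w\in B(x,9r)$ and choose $e\in E_2$ with $d(w,e)<\epsilon r$. The set $E_1\cap\cB(e,\epsilon r)$ has measure at least $(\epsilon r)^Q/M$, so it contains a point $p\notin D_k$.
\end{proof}

\section{Weak biLipschitzness}\label{s:weak}

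We keep the notation of Section \ref{s:carleson} and now assume all the hypotheses on $X$ and $Y$ in the first part of Theorem \ref{t:main}. We regard $Y$ as a subset of an $n$-manifold $\cM$. Set
\begin{align}
\rho=\frac1{20N},\qquad s=\frac{\rho}{8L},\qquad\sigma=\frac{c_1s}{N},\qquad\epsilon=\frac{\sigma}{10L}, \label{e:parameters}
\end{align}
where $c_1=c_1(n,L)\in(0,1)$ is chosen in the proof of the next lemma. That lemma finds a point near $x$ at which $f$ has odd degree, with room to spare.

\begin{lemma}\label{l:odd}
Let $(x,k)$ be good and put $r=r_k$. There are an open set $V\subseteq B(x,sr)$ and a point $v\in V$ such that
\begin{align*}
f(\partial V)\cap B(f(v),\sigma r)=\emptyset\qquad\text{and}\qquad\deg(f,V,f(v))=1.
\end{align*}
\end{lemma}

\begin{proof}
Rescale so that $r=1$. Put $K=\cB(x,s)$ and $\eta=6N\sigma=6c_1s$. In this proof $C$ depends only on $n$ and $L$, and $c_1$ is taken so small that $C\eta<s/8$ for each of the finitely many constants $C$ that occur.

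\emph{Step 1: a map to a polyhedron.} The set $f(\cB(x,10))$ is compact and $\cM$ has covering dimension $n$. So $\cM$ has a locally finite cover by relatively compact open sets $W_i$ such that no point lies in more than $n+1$ of them and
\begin{align}
\diam\big(W_i\cap f(\cB(x,10))\big)<\sigma. \label{e:mesh}
\end{align}
Let $\{\phi_i\}$ be a partition of unity with $\supp\phi_i\subseteq W_i$. Only finitely many of the supports meet $f(K)$. For each of these choose $y_i\in\supp\phi_i\cap f(K)$.

The compact set $K\cap f^{-1}(\supp\phi_i)$ lies in $P(y_i,3\sigma)$. Let $U_{i,a}$ be the components of $P(y_i,3\sigma)$ that meet it. They are open and finite in number, and by Lemma \ref{l:good}(a) they have diameter at most $\eta$. Their closures lie in $B(x,10)$, so
\begin{align}
f(\partial U_{i,a})\cap B(y_i,3\sigma)=\emptyset. \label{e:boundary}
\end{align}
The functions $\chi_{U_{i,a}}\cdot(\phi_i\circ f)$ form a continuous partition of unity on $K$. They are the barycentric coordinates of a map $h:K\to\Sigma$. Here $\Sigma$ is the finite simplicial complex whose simplices are the supports of the points $h(p)$, $p\in K$, and their faces. The vertices $(i,a)$ of a simplex have distinct indices $i$, and the corresponding sets $W_i$ have a common point. Hence $\dim\Sigma\le n$.

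\emph{Step 2: $h$ has odd degree over some simplex.} Define $g:\Sigma\to X$ by sending the vertex $(i,a)$ to a point of $U_{i,a}$ and extending over the skeleta by contractibility. The image of each simplex has diameter at most $C\eta$, and
\begin{align}
d(g(h(p)),p)\le C\eta\qquad\text{for all }p\in K. \label{e:close}
\end{align}
Let $K'=\cB(x,s/4)$, and let $\omega\in H_n(K,K\setminus K')\cong H_n(X,X\setminus K')$ be the fundamental class. Represent it by a relative cycle whose singular simplices have diameter less than $\eta$. By \eqref{e:close} and contractibility, we can join each of these simplices to its composition with $g\circ h$ by a homotopy of diameter at most $C\eta$. We do this by induction on the dimension, compatibly on faces. The homotopies of the boundary simplices miss $x$. Hence $(g\circ h)_*\omega$ is the generator of $H_n(X,X\setminus\{x\})$.

Let $\Sigma'$ be the subcomplex of those simplices whose image under $g$ misses $x$. By \eqref{e:close}, $h(K\setminus K')\subseteq\Sigma'$. It follows that $h_*\omega\ne0$ in $H_n(\Sigma,\Sigma')$. As $\dim\Sigma\le n$, this class is a nonzero sum of $n$-simplices outside $\Sigma'$. Let $\tau$ be one of them, with barycenter $b$. Since $x\in g(\tau)$, we have $h^{-1}(\tau)\subseteq B(x,C\eta)$. The interior of $\tau$ is open in $\Sigma$, and $h$ has degree $1$ at $b$.

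\emph{Step 3: from $h$ to $f$.} Let $(i_0,a_0),\dots,(i_n,a_n)$ be the vertices of $\tau$, and put
\begin{align*}
V=\bigcap_{j=0}^nU_{i_j,a_j},\qquad W=\bigcap_{j=0}^n\{y\in\cM:\phi_{i_j}(y)>0\}.
\end{align*}
The set $V$ contains $h^{-1}(b)$, which is nonempty, so $V\subseteq B(x,s)$. By \eqref{e:mesh} and \eqref{e:boundary}, $f(\partial V)$ misses $W$. On $W$ all the other functions $\phi_i$ vanish, so $\phi=(\phi_{i_0},\dots,\phi_{i_n})$ maps $W$ to the interior of $\tau$. The preimage of that interior under $h$ is $V\cap f^{-1}(W)$, and on this set $h=\phi\circ f$.

The set $K_b=\phi^{-1}(b)\subseteq W$ is compact. The map that defines the degree of $h$ at $b$ factors through $H_n(W,W\setminus K_b)$. So $f$ carries the fundamental class to a nonzero element of this group. That element has nonzero restriction to some $y\in K_b$, which means that $\deg(f,V,y)=1$. In particular $y=f(v)$ for some $v\in V$. Finally, $d(y,y_{i_j})<\sigma$ for each $j$ by \eqref{e:mesh}, so \eqref{e:boundary} shows that $f(\partial V)$ misses $B(y,\sigma)$.
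\end{proof}

We now use the scarcity of double points twice: first to transfer the odd degree from $v$ to $x$, and then to keep distant points apart.

\begin{lemma}\label{l:weak}
Let $(x,k)$ be good and put $r=r_k$. Then
\begin{align*}
f(B(x,r))\supseteq B(f(x),\rho r/L).
\end{align*}
Moreover, $d(f(x),f(x'))\ge\rho r/(2L)$ for every $x'\in X$ with $r\le d(x,x')<2r$.
\end{lemma}

\begin{proof}
Rescale so that $r=1$. Let $U$ be the component of $P(f(x),\rho)$ that contains $x$. By Lemma \ref{l:good}(a), $\diam U\le1/10$. Hence $f(\partial U)$ misses $B(f(x),\rho)$, and by \eqref{e:degree}, $\deg(f,U,\cdot)$ is constant on $B(f(x),\rho/L)$. We show that the constant is $1$.

Take $V$ and $v$ from Lemma \ref{l:odd}. By Lemma \ref{l:good}(b) there is $p\in E$ satisfying \eqref{e:simple} with $d(p,v)\le2\epsilon$. Then $d(f(p),f(v))\le2\epsilon<\sigma/L$, so $\deg(f,V,f(p))=1$ by \eqref{e:degree}.

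We claim that $B(p,3\epsilon)\subseteq U\cap V$. This ball contains $v$ and lies in a connected subset of $B(p,3L\epsilon)$. By \eqref{e:relative}, the image of that subset is within $(3L+2)\epsilon<\sigma$ of $f(v)$. So the subset misses $\partial V$ and lies in $V$. Also $B(p,3\epsilon)\subseteq B(x,2s)$, and $B(x,2s)$ lies in a connected subset of $B(x,2Ls)$. The image of this subset lies in $B(f(x),\rho)$, so the subset lies in $U$. This proves the claim.

Both $U$ and $V$ lie in $B(p,4)$. By \eqref{e:simple} and the claim, they contain the same preimages of $f(p)$. Therefore
\begin{align*}
\deg(f,U,f(p))=\deg(f,V,f(p))=1.
\end{align*}
Since $d(f(p),f(x))\le2s<\rho/L$, the constant is indeed $1$. Thus
\begin{align}
B(f(x),\rho/L)\subseteq f(U), \label{e:open}
\end{align}
which proves the first statement.

Suppose now that $1\le d(x,x')<2$ and $d(f(x),f(x'))<\rho/(2L)$. Choose $p'\in E$ satisfying \eqref{e:simple} with $d(p',x')\le2\epsilon$. Then $f(p')\in B(f(x),\rho/L)$. By \eqref{e:open}, $f(p')=f(q)$ for some $q\in U$. But $1/2\le d(p',q)\le3$, which contradicts \eqref{e:simple}.
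\end{proof}

\section{Proof of main theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
It suffices to treat a compact set $E\subseteq\cB(x_0,R/2)$ and a continuous map satisfying \eqref{e:relative}. For the first part of the theorem this is clear. For the second, cover $E$ by boundedly many closed balls of radius $R'/2$, where $R'=R/C$. Apply Lemma \ref{l:extension} at scale $R'$ to the part of $E$ in each ball, and divide the metric of $Y$ by a constant. Then use the result on each ball with $\delta/C$ in place of $\delta$.

Rescale so that $R=1$. Let $M=C_2/\delta$, where $C_2$ is a large constant, and define the parameters by \eqref{e:parameters}. Then $\rho$ is comparable to $M^{-2}$ and $\epsilon$ is comparable to $M^{-4}$. For $x\in E_2$ let $\mathcal K(x)$ be the set of $k\ge0$ such that $(x,k)$ is bad. By \eqref{e:bad} and Chebyshev's inequality, there is an integer $m\le M^C$ such that the Borel set
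\begin{align*}
E_3=\{x\in E_2:\#\mathcal K(x)\le m\}
\end{align*}
satisfies $|E_2\setminus E_3|\le1/M$.

We use a random version of the coding argument of \cite{jones}. For each $k\ge0$ there is a Borel coloring $\gamma_k:E\to\{1,\dots,T\}$, with $T=T(Q,L)$, such that
\begin{align*}
r_k\le d(x,y)<2r_k\quad\Longrightarrow\quad\gamma_k(x)\ne\gamma_k(y).
\end{align*}
To get it, take a maximal $r_k/3$-separated subset of $E$ and color it so that points within $3r_k$ of each other have different colors. Then give each point of $E$ the color of a nearest point of this subset.

For a sequence of colors $a=(a_k)_{k\ge0}$, let
\begin{align*}
F(a)=\{x\in E_3:\gamma_k(x)=a_k\text{ for all }k\in\mathcal K(x)\}.
\end{align*}
Let $x,y\in F(a)$ be distinct, and choose $k$ with $r_k\le d(x,y)<2r_k$. The pairs $(x,k)$ and $(y,k)$ cannot both be bad, since then $\gamma_k(x)=a_k=\gamma_k(y)$. Lemma \ref{l:weak}, applied to a good one, gives
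\begin{align*}
d(f(x),f(y))\ge\frac{\rho}{4L}\,d(x,y).
\end{align*}
So \eqref{e:bilip} holds on $F(a)$.

If the $a_k$ are independent and uniformly distributed, then each $x\in E_3$ lies in $F(a)$ with probability at least $T^{-m}$. Take $J=\lceil T^m\log M\rceil$ independent sequences. Each $x\in E_3$ is missed by all $J$ sets with probability at most $1/M$. So for some choice, the sets cover all of $E_3$ except for measure $|E|/M$. Replace them by compact subsets $F_1,\dots,F_J$, losing measure at most $1/M$ in total. Then $|E_2\setminus\bigcup_iF_i|\le C/M$, and Lemma \ref{l:regular} gives
\begin{align*}
\Hd^Q_\infty\Big(f\Big(E\setminus\bigcup_iF_i\Big)\Big)\le C/M.
\end{align*}
This is at most $\delta$ if $C_2$ is large. Finally, $J\le\exp(\delta^{-C})$ for a suitable $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:connected}]
Rescale so that $R=1$, and take $\rho=1/(20N)$ and $\epsilon=\rho/4$. Section \ref{s:carleson} and the coding argument apply as they stand, so we only need a replacement for Lemma \ref{l:weak}.

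Let $(x,k)$ be good, let $d(x,y)\ge r_k$, and let $\Gamma$ be a connected set containing $x$ and $y$. Suppose that $\diam f(\Gamma)<\rho r_k$. By Lemma \ref{l:good}(a), $\Gamma\cap B(x,10r_k)$ is covered by at most $N$ balls of radius $\rho r_k$. The function $d(x,\cdot)$ takes every value in $[0,r_k]$ on this set. Hence $r_k\le2N\rho r_k=r_k/10$, a contradiction.

If $f$ is a homeomorphism onto a space of bounded turning, take $\Gamma$ to be the preimage of a connected set that joins $f(x)$ to $f(y)$ and has diameter comparable to $d(f(x),f(y))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sard}]
The space $X$ is separable, so we may work in one ball $E=\cB(x_0,1/2)$, with $R=1$ and $f$ $1$-Lipschitz. By Lemma \ref{l:regular}, it is enough to prove (a) and (b) at almost every $x\in E_2$, for each large integer $M$.

By Lemma \ref{l:carleson} and Fubini's theorem, almost every $x\in E_2$ is a density point of $E_2$ and satisfies
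\begin{align*}
\lim_{k\to\infty}r_k^{-Q}\,|(A_k\cup D_k)\cap B(x,\Lambda r_k)|=0\qquad\text{for every }\Lambda\ge1.
\end{align*}
For such $x$ and each $\Lambda$, once $k$ is large, the pair $(e,k)$ is good for every $e\in E_2\cap B(x,\Lambda r_k)$. Part (a) now follows from Lemma \ref{l:weak}.

For (b), fix $\theta>0$ and let $p,q\in B(x,r)$ satisfy $d(p,q)\ge\theta r$. Choose $e\in E_2$ with $d(e,p)=o(r)$, and choose $k$ with $r_k\le d(e,q)<2r_k$. For small $r$ we have $d(x,e)<\Lambda r_k$, with $\Lambda$ depending only on $\theta$. So $(e,k)$ is good, and Lemma \ref{l:weak} gives
\begin{align*}
d(f(p),f(q))\ge\frac{\rho}{4L}\,d(p,q)-o(r).
\end{align*}
As $\theta$ is arbitrary, (b) follows.
\end{proof}

\begin{remark}
Let $Y$ be any $n$-manifold with a length metric, and let $f:\R^n\to Y$ be $\alpha$-H\"older with $0<\alpha<1$. Then $\Hd^{n/\alpha}(f(\R^n))=0$.

To see this, give $\R^n$ the metric $d(x,y)=|x-y|^\alpha$ and normalize $f$ to be $1$-Lipschitz. Suppose that $x$ satisfies (a) and (b) of Corollary \ref{c:sard}, with $c\le1$. Take $y$ with $d(x,y)=cr/4$, and join $f(x)$ to $f(y)$ by a path of length less than $cr/2$. Cut the path into $m$ arcs of equal length. By (a), the division points lift to a chain from $x$ to $y$ in $B(x,r)$. By (b), consecutive points of the chain are within $r/m$ of each other when $r$ is small. The Euclidean triangle inequality then gives $cr/4\le m^{\alpha-1}r$, which is false for large $m$. So $Z=\R^n$.
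\end{remark}

\end{document}
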